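\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\br}{Br}
\DeclareMathOperator{\gal}{Gal}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathbf{F}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remi}[thm]{Reminder}
\newtheorem{quest}[thm]{Question}

\title{Even covers and unirationality of conic bundles\\ over quasi-finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Boughattas proved that a conic bundle over $\PP^1_k$, with $k$ quasi-finite of characteristic not $2$, is unirational if its non-split fibres lie over rational points, one point of degree~$2$ and one point of odd degree. We give a short proof of this theorem, in which his induction is replaced by an explicit polynomial when $k$ is finite and by the pigeonhole principle when $k$ is infinite. We also recover his theorem on $R$-equivalence. A separate construction removes the hypothesis on the fibres over finite fields, and thus answers a question of Yanchevski\u{\i}.
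\end{abstract}

\section{Introduction}

A variety over a field $k$ is \textit{unirational} if it is dominated, over $k$, by a projective space. We study this property for the following surfaces.

\begin{defi}
A \textit{conic bundle} $f:X\to\PP^1_k$ is a flat proper morphism from an integral scheme, whose geometric fibres are plane conics and whose generic fibre is smooth. A closed fibre is \textit{non-split} when it is singular and, over its residue field, irreducible. The finitely many closed points of $\PP^1_k$ with such a fibre form the \textit{non-split locus} of $f$.
\end{defi}

Whether a rational point suffices to make $X$ unirational is a problem going back to Iskovskikh. In characteristic not $2$, it does when there are at most seven singular geometric fibres, the last case being due to Koll\'ar and Mella \cite{KM}. It also does over several classes of large fields, see \cite{Yan} and the account in \cite[\S1]{Bou}. Over a finite field a rational point always exists, and the problem takes the following form \cite[Question 1.3]{Bou}.

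\begin{quest}[Yanchevski\u{\i}]\label{question}
Is every conic bundle over the projective line over a finite field unirational?
\end{quest}

Mestre \cite{Mes} obtained a positive answer in odd characteristic when the field is large compared with the degree of the non-split locus. Boughattas \cite{Bou} replaced this bound by a condition on the degrees of the individual points, and allowed the following ground fields.

\begin{defi}
A perfect field is \textit{$2$-quasi-finite} if its absolute Galois group is of the form $\prod_{p\in S}\mathbf{Z}_p$, with $S$ a set of primes containing $2$.
\end{defi}

Finite fields and $\mathbf{C}((t))$ are examples. Our first aim is a simpler proof of his main theorem \cite[Theorem 1.5]{Bou}. It is stated there for regular $X$, an assumption that we shall not need.

\begin{thm}[Boughattas]\label{main}
Let $k$ be $2$-quasi-finite of characteristic not $2$, and let $f:X\to\PP^1_k$ be a conic bundle with non-split locus $B$. Suppose that:
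\begin{itemize}
\item[($\star$)] \textit{all points of $B$ are rational, except possibly for one point of degree $2$ and one point of odd degree.}
\end{itemize}
Then $X$ is unirational.
\end{thm}

As in \cite{Mes} and \cite{Bou}, one looks for a cover $\PP^1_k\to\PP^1_k$ all of whose local degrees above $B$ are even. The essential case is that of rational points. In \cite{Bou} it is treated by induction on $|B|$: one pulls $B$ back along a double cover, sorts its points into split and inert ones, and twists the cover so that their number drops. Our argument does not follow $B$ up a tower. If $k$ is finite, we write down a composite of quadratic polynomials that ramifies at every rational point of the \emph{source}, and this one cover works for all $B\subset\PP^1(k)$. If $k$ is infinite, the pigeonhole principle shows that a single double cover is enough.

Two more ingredients of \cite{Bou} disappear. We make the point of degree $2$ a branch point, so the Galois descent used to make it inert \cite[Lemma 4.1, Corollary 4.2]{Bou} is unnecessary. And we pass from covers to unirationality by finding local points on the generic conic, with no regular models or corestriction maps.

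\medskip

Recall that \textit{$R$-equivalence} on $X(k)$ is generated by identifying the points of $g(\PP^1(k))$, for each morphism $g:\PP^1_k\to X$. It is \textit{trivial} if there is exactly one class. The next statement is \cite[Theorem 1.8]{Bou} when at most one point of $B$ is not rational.

\begin{thm}\label{Rmain}
Under the hypotheses of Theorem \ref{main}, $R$-equivalence on $X(k)$ is trivial.
\end{thm}

Finally, condition ($\star$) can be removed over finite fields, which answers Question \ref{question}.

\begin{thm}\label{finite}
Let $k$ be a finite field and $X\to\PP^1_k$ any conic bundle. Then $X$ is unirational and $R$-equivalence on $X(k)$ is trivial.
\end{thm}

Characteristic $2$ is elementary. In odd characteristic the statement was, to our knowledge, only known under a conjecture on the Brauer--Manin obstruction \cite[Corollary 5.3]{Bou}.

\subsection*{Outline of the paper}

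Section \ref{secPrelim} introduces even covers and lists the classical facts that we use. Section \ref{secCrit} relates even covers to unirationality and $R$-equivalence. The covers needed for Theorem \ref{main} are built in \S\ref{subCovers}, and its proof ends in \S\ref{subMain}. It uses neither \S\ref{subRcrit} nor anything after \S\ref{subMain}. Theorem \ref{Rmain} is proved in \S\ref{subR} and Theorem \ref{finite} in Section \ref{secFinite}. No result of \cite{Bou} is assumed.

\section{Preliminaries}\label{secPrelim}

Until \S\ref{subFinite}, the field $k$ is $2$-quasi-finite of characteristic not $2$.

\subsection{Notations}

A \textit{cover} is a non-constant $k$-morphism $\varphi:\PP^1_k\to\PP^1_k$. We write $u$ for the coordinate on the source and $t$ for that on the target. The \textit{local degree} of $\varphi$ at a closed point $x$ is the product of its ramification index and its residue degree $[\kappa(x):\kappa(\varphi(x))]$.

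\begin{defi}
For a finite set $B$ of closed points of $\PP^1_k$, let $B_\varphi$ be the set of points of $\varphi^{-1}(B)$ at which the local degree is odd. We call $\varphi$ \textit{even over $B$} if $B_\varphi=\emptyset$.
\end{defi}

Local degrees multiply under composition, which has two consequences.
\begin{itemize}
\item[(C1)] If $\psi$ is even over $B_\varphi$, then $\varphi\circ\psi$ is even over $B$.
\item[(C2)] If $\varphi$ is a composite of covers of degree $2$, its local degrees are powers of $2$. Each point of $B_\varphi$ is then unramified and has the same residue field as its image.
\end{itemize}

\subsection{Squares and conics over $2$-quasi-finite fields}

\begin{remi}\label{facts}
Let $\kappa$ be a finite extension of $k$.
\begin{itemize}
\item[(a)] The group $\kappa^\times/\kappa^{\times2}$ has order $2$. A non-square of $\kappa$ becomes a square in a finite extension exactly when that extension has even degree.
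\item[(b)] One has $\br(\kappa)=0$, so every smooth conic over $\kappa$ is isomorphic to $\PP^1_\kappa$.
\item[(c)] A smooth conic over $k(u)$ has a rational point as soon as it has a point over the completion of $k(u)$ at every closed point of $\PP^1_k$.
\end{itemize}
\end{remi}

Assertion (a) is Galois theory, since the absolute Galois group of $\kappa$ is again isomorphic to $\prod_{p\in S}\mathbf{Z}_p$. This group has cohomological dimension $1$ and $\kappa$ is perfect, whence (b) by \cite[II, \S3.1]{Ser}. Assertion (c) comes from Faddeev's theorem \cite[\S6.4]{GS}: for $k$ perfect, a class in $\br(k(u))$ whose residues at all closed points vanish lies in $\br(k)$. Indeed, residues are computed on the completions, and here $\br(k)=0$.

We fix a non-square $\varepsilon\in k^\times$.

\section{A unirationality criterion}\label{secCrit}

In this section $f:X\to\PP^1_k$ is a conic bundle with non-split locus $B$. The two statements below are versions of \cite[Theorem 3.1 and Corollary 3.8]{Bou}; the underlying principle is due to Enriques.

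\subsection{Lifting even covers}

\begin{prop}\label{crit}
If a cover $\varphi$ is even over $B$, then $\varphi=f\circ g$ for some morphism $g:\PP^1_k\to X$, and $X$ is unirational.
\end{prop}

\begin{proof}
Let $C$ be the generic fibre of $f$, and embed $k(t)$ in $k(u)$ by $t=\varphi(u)$. Take a closed point $x$ of the source, put $s=\varphi(x)$, and let $F\subset E$ be the completions of $k(t)$ at $s$ and of $k(u)$ at $x$. We claim that $C(E)\neq\emptyset$.

If $s\notin B$, the fibre $X_s$ is smooth or consists of two lines defined over $\kappa(s)$. By Reminder \ref{facts}(b) it has a smooth $\kappa(s)$-point. As $f$ is flat, Hensel's lemma lifts this point to $C(F)$.

If $s\in B$, diagonalise $C$ over $F$. Two of the three coefficients have valuations of equal parity, so $C$ has an equation
\[
z_0^2-bz_1^2=cz_2^2
\]
with $b$ a unit and $c\in F^\times$. If the residue degree of $E/F$ is even, then $b$ is a square in $E$ by Reminder \ref{facts}(a) and Hensel's lemma, which gives the point $(\sqrt b:1:0)$. Otherwise the ramification index is even, so $c$ is a unit times a square in $E$. Then $C_E$ has smooth reduction, and it has a point by Reminder \ref{facts}(b) and Hensel's lemma.

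By the claim and Reminder \ref{facts}(c), $C$ has a $k(u)$-point. It extends to the required morphism $g$ because $X$ is proper. Moreover $C_{k(u)}\simeq\PP^1_{k(u)}$, so $k(X)$ embeds in a rational function field in two variables over $k$.
\end{proof}

\subsection{The corresponding criterion for $R$-equivalence}\label{subRcrit}

Let $\sim_B$ be the equivalence relation on $\PP^1(k)$ generated by identifying the points of $\varphi(\PP^1(k))$, for each cover $\varphi$ that is even over $B$. This makes sense for any finite set $B$ of closed points. By (C1), for any cover $\pi$,
\begin{equation}\label{push}
x\sim_{B_\pi}x'\quad\Longrightarrow\quad\pi(x)\sim_B\pi(x').
\end{equation}

\begin{cor}\label{Rcrit}
If $\sim_B$ has a single class, then $R$-equivalence on $X(k)$ is trivial.
\end{cor}

\begin{proof}
Let $s\in\PP^1(k)$. By Reminder \ref{facts}(b), the reduced fibre over $s$ is a copy of $\PP^1_k$, or two copies meeting at a rational point, or a pair of conjugate lines whose intersection is its only rational point. So $X_s(k)$ is non-empty and lies in one $R$-equivalence class. By Proposition \ref{crit}, this class is the same for all $s\in\varphi(\PP^1(k))$ when $\varphi$ is even over $B$.
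\end{proof}

\section{Proof of the main results}

\subsection{Even covers over rational points}\label{subCovers}

Let $h\in k[t]$ be separable of degree $2$. The smooth projective conic with affine equation $y^2=h(t)$ is isomorphic to $\PP^1_k$, so projection to $t$ defines a cover $\pi_h$ of degree $2$. It is even over each closed point $s\in\mathbf{A}^1_k$ at which $h(s)\in\kappa(s)$ is zero or a non-square.

\begin{lem}\label{rational}
For every finite set $B\subset\PP^1(k)$, some cover is even over $B$.
\end{lem}

\begin{proof}
Suppose that $k=\{a_1,\dots,a_q\}$ is finite, and define polynomials
\[
\varphi_0(u)=u,\qquad
\varphi_i(u)=\bigl(\varphi_{i-1}(u)-\varphi_{i-1}(a_i)\bigr)^2\quad(1\le i\le q).
\]
The cover $\varphi_i$ ramifies at $a_i$ and at $\infty$. Since $\varphi_q$ is a polynomial in each $\varphi_i$, it ramifies at every rational point. By (C2), a point of $B_{\varphi_q}$ would be rational and unramified. Hence $B_{\varphi_q}=\emptyset$.

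Suppose that $k$ is infinite, and choose the coordinate so that $B\subset k$. The map
\[
k\setminus B\longrightarrow(k^\times/k^{\times2})^B,\qquad x\longmapsto(b-x)_{b\in B}
\]
has a finite target, so it takes the same value at two distinct elements $x,x'$. The polynomial $h=\varepsilon(t-x)(t-x')$ is then a non-square at every $b\in B$, and $\pi_h$ is even over $B$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{subMain}

By Proposition \ref{crit}, it suffices to find a cover that is even over $B$. Enlarging $B$, we may suppose that it consists of rational points, a point $P\in\mathbf{A}^1_k$ of degree $2$ and a point $Q\in\mathbf{A}^1_k$ of odd degree. Let $p\in k[t]$ be the minimal polynomial of $P$. As $\varepsilon$ is a non-square in $\kappa(Q)$, we can choose $h\in\{p,\varepsilon p\}$ with $h(Q)$ a non-square. Then $\pi_h$ is even over $\{P,Q\}$, so $B_{\pi_h}$ consists of rational points by (C2). Lemma \ref{rational} gives a cover $\psi$ that is even over $B_{\pi_h}$, and $\pi_h\circ\psi$ is even over $B$ by (C1).\qed

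\begin{rem}
Twisting by $\varepsilon$ to make $Q$ inert is taken from \cite[\S4.2]{Bou}. Colouring an infinite field by square classes is a device of Im and Larsen \cite{IL}, who combine it with the Hales--Jewett theorem to find points on hyperelliptic curves.
\end{rem}

\subsection{Proof of Theorem \ref{Rmain}}\label{subR}

By Corollary \ref{Rcrit}, it suffices to show that $\sim_B$ has one class for every finite set $B$ satisfying ($\star$). We use the covers $\rho_c(u)=cu^2$, with $c\in\{1,\varepsilon\}$. They fix $0$ and $\infty$ and are even over these two points.

Suppose first that $B\subset\PP^1(k)$. Here we do borrow the counting idea of \cite[Lemma 4.4]{Bou}, and argue by induction on $|B|$. For $B=\emptyset$, use the identity cover. Otherwise fix $b\in B$, let $s$ be any other rational point, and choose the coordinate so that $b=0$ and $s=\infty$. Since $B_{\rho_c}=\{x\in k^\times:cx^2\in B\}$, we have
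\[
|B_{\rho_1}|+|B_{\rho_\varepsilon}|=2\,|B\setminus\{0,\infty\}|<2\,|B|.
\]
The induction hypothesis thus applies to one of these two sets, and \eqref{push} gives $b\sim_Bs$.

In general, we may suppose that $B$ consists of rational points and of $P,Q$ as in \S\ref{subMain}. Let $p$ be a binary quadratic form defining $P$. Each $s\in\PP^1(k)$ has a well-defined class $p(s)\in k^\times/k^{\times2}$. Both classes occur, because the conics $p=cz^2$ have rational points. So it is enough to prove $s\sim_Bs'$ when the classes $p(s)$ and $p(s')$ differ. Choose the coordinate so that $s=0$ and $s'=\infty$. For either value of $c$, the norm of $t(P)/c$ from $\kappa(P)$ to $k$ has class $p(s)/p(s')$, so $t(P)/c$ is a non-square. If $Q\notin\{0,\infty\}$, pick $c$ such that $t(Q)/c$ is a non-square too. Then $\rho_c$ is even over $\{P,Q\}$, and $B_{\rho_c}$ consists of rational points by (C2). The first case and \eqref{push} give $s\sim_Bs'$.\qed

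\begin{rem}
In the cited version of \cite{Bou}, Lemma 4.4 requires the even cover to be totally ramified over two given points, and this is used for $R$-equivalence. That requirement cannot always be met. Such a cover is $u\mapsto cu^{2^j}$ in suitable coordinates, and it has local degree $1$ at $u=1$, so it is not even over $\PP^1(k)$ for $k$ finite. Working with the relation $\sim_B$ avoids the difficulty, which does not affect the unirationality argument of \cite{Bou}.
\end{rem}

\section{Arbitrary conic bundles over finite fields}\label{secFinite}

Theorem \ref{finite} rests on the following statement.

\begin{prop}\label{allB}
Let $k$ be a finite field of odd characteristic and $B$ any finite set of closed points of $\PP^1_k$. There is a cover that is even over $B$ and fixes $0$ and $\infty$.
\end{prop}

Apart from a preliminary squaring, the cover has the form $\theta(L(u^2)^n)$ with $L$ additive. The maps $\theta$ and $v\mapsto v^n$ pull the relevant points back to eigenvectors of a Frobenius map. The polynomial $L$ rescales these eigenvectors, and the scalars are chosen so that the last double cover is inert. Viewing additive polynomials as polynomials in Frobenius goes back to Ore \cite{Ore}, and their powers $L^n$ occur in Cohen's work on exceptional polynomials \cite{Coh}. We also need the polynomial analogue of Dirichlet's theorem, due to Kornblum and Artin.

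\begin{remi}[{\cite[Theorem 4.8]{Ros}}]\label{dirichlet}
Let $k$ be a finite field and $A,M\in k[T]$ coprime, with $M$ non-constant. In every sufficiently large degree there is a monic irreducible polynomial congruent to $A$ modulo $M$.
\end{remi}

\subsection{Proof of Proposition \ref{allB}}

Replacing $B$ by $B_\rho$, where $\rho(u)=u^2$, we may suppose by (C1) that $0,\infty\notin B$. In an algebraic closure $\overline k$, choose a finite extension $\FF_q$ of $k$ containing all geometric points of $B$. Put $m=q-1$, and let $K\subset\overline k$ be the union of the extensions of $\FF_q$ of odd degree.

\medskip
\noindent\textit{Step 1: the function $\theta$.} Set
\[
\theta(y)=y+\frac{y^m}{y^m-1},\qquad Y=\{y\in K:\theta(y)\in\FF_q^\times\}.
\]
The set $Y$ is finite and stable under $\gal(\overline k/k)$. It does not meet $\FF_q$, since $\theta$ vanishes at $0$ and has a pole at each element of $\FF_q^\times$.

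The map $y\mapsto y^m$ is injective on $Y$. Indeed, if $y$ and $\zeta y$ lie in $Y$ with $\zeta^m=1$, then $\zeta\in\FF_q$ and
\[
(\zeta-1)y=\theta(\zeta y)-\theta(y)\in\FF_q,
\]
which forces $\zeta=1$. As this map commutes with $\gal(\overline k/k)$, we have $k(y^m)=k(y)$ for $y\in Y$, and non-conjugate elements of $Y$ have non-conjugate $m$-th powers.

\medskip
\noindent\textit{Step 2: the polynomial $L$.} There is a monic irreducible $\ell=\sum c_iT^i\in k[T]$ of even degree such that $\ell(0)=-1$ and
\begin{equation}\label{nonsquare}
y\,\ell(y^m)\ \text{ is a non-square in }k(y)\text{ for all }y\in Y.
\end{equation}
To see this, note that \eqref{nonsquare} need only be checked for one $y$ in each Galois orbit. Since $k(y^m)=k(y)$, it is ensured by prescribing a non-zero class for $\ell$ modulo the minimal polynomial of $y^m$. By Step 1 these minimal polynomials are distinct from one another and from $T$. The Chinese remainder theorem and Reminder \ref{dirichlet} then provide $\ell$.

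Choose $N=q^r$, with $r$ odd, such that $Y\subset\FF_N$. The integer $n=(N-1)/m=1+q+\dots+q^{r-1}$ is odd. Let $\sigma(z)=z^N$ and
\[
L(z)=\ell(\sigma)(z)=\sum c_iz^{N^i}\in k[z].
\]
The map $L:K\to K$ is $\FF_N$-linear, and we claim that it is injective. Any $z\in K$ is killed by $\sigma^j-1$ for some odd $j$. A root of $\ell$ has norm $\ell(0)=-1$ over $k$, so it is not a $j$-th root of unity. Thus $\ell$ and $T^j-1$ are coprime, and $L(z)=0$ implies $z=0$ by B\'ezout's identity.

\medskip
\noindent\textit{Step 3: the cover.} The cover
\[
\varphi(u)=\theta\bigl(L(u^2)^n\bigr)
\]
fixes $0$ and $\infty$. If it is not even over $B$, there is $w\in\overline k$ such that $b=\varphi(w)$ lies in $\FF_q^\times$ and $[k(w):k(b)]$ is odd. In particular $w\in K$. Put $v=L(w^2)\in K$ and $y=v^n$. Then $y\in Y$, and we set $\lambda=\ell(y^m)\in\FF_N$. We have $\sigma(v)=v^{mn+1}=y^mv$ and $\sigma(y)=y$, whence
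\[
L(v)=\lambda v=\lambda L(w^2)=L(\lambda w^2).
\]
Injectivity gives $v=\lambda w^2$. As $n$ is odd, $y\lambda=\lambda^{n+1}w^{2n}$ is a square in $k(w)$. But $k(b)\subset k(y)\subset k(w)$, so $k(w)$ has odd degree over $k(y)$, and $y\lambda$ is already a square in $k(y)$. This contradicts \eqref{nonsquare}.\qed

\subsection{Proof of Theorem \ref{finite}}\label{subFinite}

Any two distinct rational points of $\PP^1_k$ can be taken as $0$ and $\infty$. In odd characteristic, the theorem therefore follows from Proposition \ref{allB}, Proposition \ref{crit} and Corollary \ref{Rcrit}.

In characteristic $2$, take the cover $t=u^2$, which fixes $0$ and $\infty$. Every element of $k(t)$ is a square in $k(u)$. The generic fibre is defined by a ternary quadratic form whose polar form is alternating, and hence has a non-zero vector in its radical. On a plane containing this vector, the quadratic form reads $\alpha z_0^2+\beta z_1^2$, so it has a non-trivial zero over $k(u)$. The last paragraph of the proof of Proposition \ref{crit} now shows that $X$ is unirational and that the cover lifts to $X$. Smooth conics over any finite field have rational points, so the proof of Corollary \ref{Rcrit} applies to these lifts and shows that $R$-equivalence is trivial.\qed

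\begin{thebibliography}{Mes96}

\bibitem[Bou24]{Bou} E.~Boughattas, \textit{Unirationality and $R$-equivalence for conic bundles over quasi-finite fields}, arXiv:2410.19686, version of October 2024.

\bibitem[Coh90]{Coh} S.~D.~Cohen, \textit{Exceptional polynomials and the reducibility of substitution polynomials}, Enseign. Math. (2) \textbf{36} (1990), 53--65.

\bibitem[GS06]{GS} P.~Gille and T.~Szamuely, \textit{Central simple algebras and Galois cohomology}, Cambridge Stud. Adv. Math. 101, Cambridge University Press, 2006.

\bibitem[IL12]{IL} B.-H.~Im and M.~Larsen, \textit{Some applications of the Hales--Jewett theorem to field arithmetic}, arXiv:1202.1185.

\bibitem[KM17]{KM} J.~Koll\'ar and M.~Mella, \textit{Quadratic families of elliptic curves and unirationality of degree $1$ conic bundles}, Amer. J. Math. \textbf{139} (2017), 915--936.

\bibitem[Mes96]{Mes} J.-F.~Mestre, article indexed as MR1381777 (1996); result and method quoted here from \cite[\S1]{Bou}.

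\bibitem[Ore34]{Ore} O.~Ore, \textit{Contributions to the theory of finite fields}, Trans. Amer. Math. Soc. \textbf{36} (1934), 243--274.

\bibitem[Ros02]{Ros} M.~Rosen, \textit{Number theory in function fields}, Grad. Texts in Math. 210, Springer, 2002.

\bibitem[Ser94]{Ser} J.-P.~Serre, \textit{Cohomologie galoisienne}, 5th ed., Lecture Notes in Math. 5, Springer, 1994.

\bibitem[Yan92]{Yan} V.~I.~Yanchevski\u{\i}, \textit{$K$-unirationality of conic bundles over large arithmetic fields}, Ast\'erisque \textbf{209} (1992), 311--320.

\end{thebibliography}

\end{document}
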